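\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb,geometry,enumerate,hyperref}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\def\bg{\bar g}
\def\tg{\tilde g}
\def\bM{\overline M}
\def\la{\langle}
\def\ra{\rangle}
\def\na{\nabla}
\def\II{\mathrm{II}}
\def\RR{\mathbb R}
\def\SS{\mathbb S}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Curvature estimates and the Dirichlet problem\\ for static anti-de Sitter metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
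\maketitle

\begin{abstract}
We prove that, for every smooth metric $\gamma$ on $\SS^2$, there is exactly one $(3+1)$-dimensional conformally compact static vacuum spacetime with cosmological constant $-3$, no horizon, and conformal infinity $-dt^2+\gamma$. Existence was known when the conformal infinity has nonnegative scalar curvature, and global uniqueness when $\gamma$ is round. The proof shares some features with the elliptic Hamilton-Ivey method of Chan-Ma-Zhang for Ricci solitons. For spacetimes of this kind with arbitrary topology, we show that the time slice is conformal to a complete negatively curved manifold, that the linearized static equations are nondegenerate, and that the curvature of the optical metric is bounded in terms of the boundary metric alone.
\end{abstract}

\section{Introduction}

Let $(M^3,g)$ be a connected Riemannian manifold and let $V$ be a positive smooth function on $M$. We say that $(M,g,V)$ is \emph{static} if
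\begin{equation}\label{static}
\na^2V=V(\Ric+3g),\qquad \Delta V=3V.
\end{equation}
These equations hold exactly when $-V^2dt^2+g$ is a vacuum spacetime with cosmological constant $-3$. They are also equivalent to $\Ric_G=-3G$ for the Riemannian metric
\begin{equation}\label{defG}
G=V^2dt^2+g\quad\text{on}\quad X=\SS^1\times M,\qquad \SS^1=\RR/\mathbb Z.
\end{equation}
The basic example is anti-de Sitter space, for which $M=\mathbb H^3$ and $V=\cosh r$. In terms of the potential $f=-\ln V$, the first equation of \eqref{static} reads
\[
\Ric+\na^2f-df\otimes df=-3g,
\]
which differs from the equation of an expanding gradient Ricci soliton only by the quadratic term. The natural boundary condition is imposed at infinity.

\begin{Definition}\label{filling}
Let $(\Sigma,\gamma)$ be a smooth closed Riemannian surface. A \emph{static filling} of $(\Sigma,\gamma)$ is a static triple $(M,g,V)$, where $M$ is the interior of a compact manifold $\bM$ with $\partial\bM=\Sigma$, such that $Z:=1/V$ extends to a smooth defining function of $\Sigma$ and the \emph{optical metric} $\bg:=V^{-2}g$ extends to a smooth metric on $\bM$ inducing $\gamma$. Two fillings are \emph{equivalent} if they are related by an isometry of the optical metrics which preserves $Z$ and is the identity on $\Sigma$.
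\end{Definition}

The spacetime of a static filling has no horizon, and its conformal infinity is $[-dt^2+\gamma]$. Every strictly static conformal structure on $\RR\times\Sigma$ can be written in this way. The Dirichlet problem asks whether a given $\gamma$ has a static filling and whether that filling is unique. In the AdS/CFT correspondence, the filling is the proposed description of the vacuum state of a field theory on $(\Sigma,\gamma)$; see \cite{HW16}.

The round sphere is well understood. Its uniqueness theorem originates with Boucher-Gibbons-Horowitz, and the proofs use positive mass theorems (see \cite{CGP20} for other boundaries of constant curvature).

\begin{Theorem}\cite{BGH84,CH03,Qin04,Wan05}\label{round}
Anti-de Sitter space is the only orientable static filling of the unit round sphere.
\end{Theorem}

Metrics close to the round one are covered by the perturbation theory of Graham-Lee \cite{GL91}, Biquard \cite{Biq00} and Lee \cite{Lee06}. The closest earlier result for large data is due to Anderson-Chru\'sciel-Delay. It rests on Anderson's degree theory \cite{And08}.

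\begin{Theorem}\cite{ACD02}\label{ACD}
Every smooth strictly static Lorentzian metric of nonnegative scalar curvature on $\RR\times\SS^2$ is the conformal infinity of a strictly static vacuum metric on $\RR^4$ with negative cosmological constant.
\end{Theorem}

Theorem \ref{ACD} leaves two problems open. The sign condition is needed for the compactness theory behind the degree, so the theorem says nothing about general boundary metrics. Moreover, a degree counts solutions with signs and does not show that there is only one. We settle both problems.

\begin{Theorem}\label{main}
Every smooth Riemannian metric $\gamma$ on $\SS^2$ has a static filling, and this filling is unique up to equivalence. The manifold $\bM$ is a ball, and, modulo diffeomorphisms, $(\bg,Z)$ depends continuously on $\gamma$ in the $C^\infty$ topology.
\end{Theorem}

\begin{Corollary}\label{cor}
Let $\gamma$ be any smooth metric on $\SS^2$.
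\begin{enumerate}[(1)]
\item Every isometry of $\gamma$ extends to an isometry of its static filling which preserves $V$.
\item For every $L>0$, the class $[dt^2+\gamma]$ on $(\RR/L\mathbb Z)\times\SS^2$ is the conformal infinity of a smoothly conformally compact Einstein metric on $\SS^1\times B^3$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
The classes in Corollary \ref{cor}(2) can have negative Yamabe constant. For instance, let $\gamma$ contain a sufficiently large compact part of the hyperbolic thrice-punctured sphere, and let $K$ be its Gauss curvature. A function $\phi$ which equals $1$ on the thick part and is cut off deep in the cusps satisfies $\int(8|\na\phi|^2+2K\phi^2)<0$.
\end{Remark}

\begin{Remark}
Uniqueness is asserted among the fillings of Definition \ref{filling}. It fails if horizons are allowed, as the Schwarzschild-anti-de Sitter metrics show. We do not prove existence or uniqueness for boundaries of positive genus.
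\end{Remark}

Our approach comes from the theory of Ricci solitons. Deruelle \cite{Der16} solved the corresponding Dirichlet problem for expanding solitons by a continuity method, assuming nonnegative curvature. Chan-Ma-Zhang then found that, in dimension three, the sign of the curvature can be deduced from the equation and the behavior at infinity.

\begin{Theorem}\cite{CMZ21}\label{CMZ}
A complete noncompact $3$-dimensional expanding gradient Ricci soliton with $-o(r^{-2})\le R\le o(r^{-1})$ near infinity is flat or has positive sectional curvature.
\end{Theorem}

Static fillings also have an automatic curvature sign. It is negative, it appears after a conformal change, and it requires no condition on $\gamma$.

\begin{Theorem}\label{neg}
For any static filling $(M,g,V)$, the metric $\tg:=V^2g$ is complete and has negative sectional curvature. If $\Sigma=\SS^2$, then $\bM$ is a ball.
\end{Theorem}

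Theorem \ref{neg} is elementary, but both halves of our continuity method depend on it. For openness we need to invert the Einstein operator $P:=D^*D-2\Rm_G$ on symmetric $2$-tensors, where $D$ is the Levi-Civita connection of $G$. Injectivity of $P$ is a hypothesis in \cite{Biq00,Lee06}, and it is verified there under upper bounds on the sectional curvature of $G$. Let $O(2)$ act on the first factor of $X$. The invariant tensors are exactly the static perturbations, and for them no hypothesis is needed.

\begin{Theorem}\label{nondeg}
For any static filling, the only $O(2)$-invariant $L^2$ solution of $Ph=0$ on $(X,G)$ is $h=0$.
\end{Theorem}

For closedness we need a priori estimates up to the conformal boundary. The next result holds regardless of the sign of the boundary curvature and of the topology of the filling.

\begin{Theorem}\label{curv}
Let $\mathcal K$ be a $C^\infty$-compact set of metrics on a closed surface $\Sigma$. There are constants $C_k=C_k(\mathcal K)$ such that every static filling of every $\gamma\in\mathcal K$ satisfies
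\[
|\bar\na^k\Rm_{\bg}|_{\bg}\le C_k\quad\text{on}\quad\bM,\qquad k=0,1,2,\dots
\]
\end{Theorem}

Let us describe the method. In dimension three the tensor $T:=Rg-2\Ric$ records all sectional curvatures. In \cite{CMZ21}, an extreme eigenvalue of $T$ is controlled by the maximum principle for the drift Laplacian $\Delta_f$. The decisive step there is to divide by the scalar curvature, which satisfies $\Delta_fR=-R-2|{\Ric}|^2$, and so to pass to the operator $\Delta_{f-2\ln R}$. Four-dimensional solitons are treated by reduction to dimension three. Similar quantities appear on the orbit space $M$ of $(X,G)$. The largest eigenvalue of $T(\tg)$ relative to $g$ is $-2S$, where $S:=3-|\na f|^2$, and
\[
\Delta_fS=2|\na f|^2S-2|\na^2f|^2 .
\]
Thus $S$ takes the place of $R$, and the maximum principle gives Theorem \ref{neg}. Next we express the curvature term in Koiso's Bochner formula \cite{Koi78} through $T$ and divide the scalar part of the perturbation by $S$. The quadratic form of $P$ then becomes a sum of squares, one of which is the Dirichlet form of $\Delta_{f-2\ln S}$. Division by $R$ in a linearized equation was used earlier for the Ricci flow by Anderson-Chow \cite{AC05}.

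Theorem \ref{curv} is proved by blowing up at the boundary, as in \cite{And08,CG18}. On the limit we bound the full curvature by the scalar curvature, in the spirit of \cite{MW15,CMZ21}, and deduce that the limit is flat. Finally, Theorem \ref{neg} and the Gauss-Bonnet theorem keep $V$ away from zero, so no horizon forms along the continuity path.

Theorems \ref{neg} and \ref{nondeg} are proved in Section 2, and Theorem \ref{curv} in Section 3. Section 4 contains the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{Negative curvature and nondegeneracy in the static case}

Throughout this section $(M,g,V)$ is a static filling. Unmarked geometric quantities refer to $g$ and barred ones to $\bg$. For any metric $\bg$ and any positive function $Z$ on $M$, the metric $G=Z^{-2}(dt^2+\bg)$ satisfies
\begin{equation}\label{conf}
\Ric_G+3G=\overline{\Ric}+2Z^{-1}\bar\na^2Z+\Big(Z^{-1}\bar\Delta Z+3Z^{-2}\big(1-|\bar\na Z|_{\bg}^2\big)\Big)(dt^2+\bg).
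\end{equation}
Hence \eqref{static} is equivalent to
\begin{equation}\label{optical}
Z\,\overline{\Ric}+2\bar\na^2Z=0,\qquad Z\bar\Delta Z=3\big(|\bar\na Z|_{\bg}^2-1\big).
\end{equation}
In particular $|\bar\na Z|_{\bg}=1$ on $\Sigma$, so $g$ and $G$ are asymptotically hyperbolic. Set
\[
p:=-\na f,\qquad H:=-\na^2f,\qquad S:=3-|p|^2,\qquad d\mu:=V\,d\mathrm{vol}_g .
\]
The operator $\Delta_f=\Delta+\na_p$ is symmetric with respect to $d\mu$. From \eqref{static} we get $R=-6$ and
\begin{equation}\label{basic}
\Ric=H+p\otimes p-3g,\qquad \Delta_ff=-3,\qquad T=-2(H+p\otimes p)=-2V^{-1}\na^2V .
\end{equation}
Since $|p|=|\bar\na Z|_{\bg}$, we have $S\to2$ at infinity. The tensors $p$ and $H$ are bounded.

The next lemma is of a kind familiar for quasi-Einstein metrics (compare \cite{CSW11,Wan11}).

\begin{Lemma}\label{Spos}
The function $S$ satisfies
\begin{equation}\label{Seq}
\Delta_fS=2|p|^2S-2|H|^2,
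\end{equation}
and $\inf_MS>0$.
\end{Lemma}

\begin{proof}
By the weighted Bochner formula and \eqref{basic},
\[
\tfrac12\Delta_f|p|^2=|H|^2+(\Ric-H)(p,p)=|H|^2+|p|^4-3|p|^2,
\]
which is \eqref{Seq}. Thus $(\Delta_f-2|p|^2)S\le0$. If $S\le0$ somewhere, then $S$ attains a nonpositive minimum, and it is constant by the strong maximum principle. This contradicts $S\to2$. So $S$ is positive, and it has a positive limit at infinity.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{neg}}]
The metric $\tg$ is complete because $g$ is complete and $\inf V>0$. The conformal transformation law and \eqref{basic} give
\begin{equation}\label{tilde}
\begin{split}
\Ric_{\tg}&=\Ric-(H-p\otimes p)-(\tr H+|p|^2)g=2p\otimes p-6g,\\
T(\tg)&=R_{\tg}\,\tg-2\Ric_{\tg}=-2Sg-4p\otimes p .
\end{split}
\end{equation}
In dimension three, the value of $T$ on a unit vector is twice the sectional curvature of the orthogonal plane. So the plane with $g$-unit normal $\nu$ has $\tg$-sectional curvature
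\begin{equation}\label{sec}
\sec_{\tg}(\nu^\perp)=-V^{-2}\big(S+2\la p,\nu\ra^2\big)<0 .
\end{equation}

By the Cartan-Hadamard theorem, the universal cover of $M$ is $\RR^3$. If $\Sigma=\SS^2$, the end $\SS^2\times[0,\infty)$ of $M$ lifts to $|\pi_1(M)|$ distinct ends of $\RR^3$. Hence $M\cong\RR^3$, and $\bM$ is a ball by Alexander's theorem.
\end{proof}

We turn to the operator $P$. Our convention is that $\la\Rm_G(h),h\ra=\sum_{a\ne b}\sec(e_a,e_b)h_ah_b$, where $e_a$ is an orthonormal eigenbasis of $h$ with eigenvalues $h_a$. Let $C^{k,\alpha}_\delta=Z^\delta C^{k,\alpha}(X,G)$ be the weighted H\"older spaces, $0<\alpha<1$. We use the following case of Lee's Fredholm theorem.

\begin{Theorem}\cite[Theorem C, Propositions D and E]{Lee06}\label{Lee}
Let $(X^4,G)$ be smoothly conformally compact with $\Ric_G=-3G$, and let $k\ge0$ and $0<\delta<3$. Then $P:C^{k+2,\alpha}_\delta\to C^{k,\alpha}_\delta$ is Fredholm of index zero, and its kernel is its $L^2$ kernel. On $1$-forms, $D^*D+3:C^{k+2,\alpha}_\delta\to C^{k,\alpha}_\delta$ is an isomorphism.
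\end{Theorem}

We always take $\delta=5/2$. Then $C^{k,\alpha}_{5/2}\subset L^2$. The hypersurface $\{Z=\varepsilon\}\subset X$ has volume $O(\varepsilon^{-3})$, so the integrations by parts below have no boundary terms. An $O(2)$-invariant symmetric $2$-tensor has the form $h=\kappa+\psi V^2dt^2$, where $\kappa$ is a symmetric $2$-tensor and $\psi$ is a function on $M$.

\begin{Lemma}\label{squares}
Let $h=\kappa+\psi V^2dt^2\in C^{2,\alpha}_{5/2}$ be trace-free and divergence-free, and let $q:=\kappa(p,\cdot)$. Then
\begin{equation}\label{sos}
\int_X\la Ph,h\ra=\int_M\Big(|W|^2+|\na\psi-2q|^2+S\Big|\kappa+\frac{\psi}{S}H\Big|^2+\frac{S^2}{2}\Big|\na\frac{\psi}{S}\Big|^2\Big)d\mu,
\end{equation}
where $W$ is the symmetric part of $A-B$ and, in a local orthonormal frame,
\[
A_{bc}:=\epsilon_{bia}\na_i\kappa_{ac},\qquad B_{bc}:=\epsilon_{jcd}\,p_j\kappa_{bd}.
\]
\end{Lemma}

\begin{proof}
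Reversing the orientation changes the signs of both $A$ and $B$, so all quadratic expressions below are globally defined. Let $e_0=V^{-1}\partial_t$. Then $D_0e_0=-p$ and $D_0Y=\la p,Y\ra e_0$ for vector fields $Y$ on $M$. Up to symmetry, the nonzero components of $Dh$ are therefore
\[
D_ih_{jk}=\na_i\kappa_{jk},\qquad D_ih_{00}=\na_i\psi,\qquad D_0h_{0i}=q_i-\psi p_i ,
\]
and the hypotheses on $h$ become
\begin{equation}\label{TT}
\tr\kappa=-\psi,\qquad \dv\kappa=\psi p-q .
\end{equation}
Let $(dh)_{abc}=D_ah_{bc}-D_bh_{ac}$. Integrating by parts and commuting derivatives gives Koiso's formula
\[
\int_X\tfrac12|dh|^2=\int_X\Big(|Dh|^2-3|h|^2-\la\Rm_G(h),h\ra\Big).
\]
Here $\frac12|dh|^2=|A|^2+|\na\psi-q+\psi p|^2$. The slices $\{t\}\times M$ are totally geodesic, and for a unit vector $Y$ tangent to $M$ we have $\sec_G(e_0,Y)=-V^{-1}\na^2V(Y,Y)=\frac12T(Y,Y)$. Hence
\[
\la\Rm_G(h),h\ra=\la T,\cof\kappa+\psi\kappa\ra,\qquad (\cof\kappa)_{ij}:=\tfrac12\epsilon_{iab}\epsilon_{jcd}\kappa_{ac}\kappa_{bd}.
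\]
Writing $Q$ for the left side of \eqref{sos}, we obtain
\begin{equation}\label{Q1}
Q=\int_M\Big(|A|^2+|\na\psi-q+\psi p|^2+3|\kappa|^2+3\psi^2-\la T,\cof\kappa\ra+2\psi\la H,\kappa\ra+2\psi\la q,p\ra\Big)d\mu .
\end{equation}

Since $p_j\na_i(\cof\kappa)_{ij}=\la A,B\ra$, the last formula in \eqref{basic} gives
\[
-\int_M\la T,\cof\kappa\ra\,d\mu=2\int_M\la\na^2V,\cof\kappa\ra\,d\mathrm{vol}_g=-2\int_M\la A,B\ra\,d\mu .
\]
We have $|B|^2=|p|^2|\kappa|^2-|q|^2$. By \eqref{TT}, the skew part of $A-B$ is determined by
\[
\epsilon_{kbc}(A-B)_{bc}=\big(\dv\kappa-\na\tr\kappa-q+(\tr\kappa)p\big)_k=(\na\psi-2q)_k .
\]
It follows that
\[
|A|^2-2\la A,B\ra=|W|^2+\tfrac12|\na\psi-2q|^2-|p|^2|\kappa|^2+|q|^2 .
\]
Furthermore,
\[
|q|^2+|\na\psi-q+\psi p|^2+2\psi\la q,p\ra=\tfrac12|\na\psi|^2+\tfrac12|\na\psi-2q|^2+|p|^2\psi^2+\la\na\psi^2,p\ra,
\]
and $\int_M(\la\na\psi^2,p\ra+3\psi^2)\,d\mu=0$ because $\Delta_ff=-3$. Substitution in \eqref{Q1} yields
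\begin{equation}\label{Q2}
Q=\int_M\Big(|W|^2+|\na\psi-2q|^2+S|\kappa|^2+2\psi\la H,\kappa\ra+\tfrac12|\na\psi|^2+|p|^2\psi^2\Big)d\mu .
\end{equation}
Finally we divide $\psi$ by $S$. By \eqref{Seq},
\[
\int_MS^2\Big|\na\frac\psi S\Big|^2d\mu=\int_M\Big(|\na\psi|^2+\frac{\Delta_fS}{S}\psi^2\Big)d\mu=\int_M\Big(|\na\psi|^2+2|p|^2\psi^2-\frac{2|H|^2}{S}\psi^2\Big)d\mu .
\]
Together with \eqref{Q2}, this gives \eqref{sos}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{nondeg}}]
By Theorem \ref{Lee}, $h\in C^{k,\alpha}_{5/2}$ for all $k$. Since $\Ric_G=-3G$, the trace and the divergence of $Ph=0$ are
\[
(D^*D+6)\tr_Gh=0,\qquad (D^*D+3)\dv_Gh=0 .
\]
So $h$ is trace-free and divergence-free. By Lemmas \ref{Spos} and \ref{squares}, there is a constant $c$ with $\psi=cS$ and $\kappa=-cH$. At infinity $\psi\to0$ and $S\to2$. Hence $c=0$.
\end{proof}

\section{Curvature estimates for the optical metric}

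In this section all geometric quantities refer to $\bg$, and we omit the bars on them. We write $E:=\Ric-\frac R3\bg$, we denote by $|{\Rm}|$ the largest absolute value of a sectional curvature at a point, and we denote by $K$ the Gauss curvature of $\gamma$. Let $z$ be the distance to $\Sigma$, so that $\bg=dz^2+\gamma_z$ in Fermi coordinates. Note that \eqref{optical} is invariant under the scaling $(\bg,Z)\mapsto(\lambda^2\bg,\lambda Z)$.

The identities in the first lemma are known (see \cite{Wan05,HW16,And08}). We include their derivation.

\begin{Lemma}\label{ids}
On any static filling,
\begin{gather}
R=6Z^{-2}\big(1-|\na Z|^2\big),\qquad \Delta Z^{-2}=6Z^{-4},\label{RZ}\\
\Delta R=-3|E|^2,\qquad \Delta E=\tfrac13(\na^2R)^\circ+\Rm*\Rm,\label{system}
\end{gather}
where $\circ$ denotes the trace-free part. The boundary is totally geodesic, $R=6K$ and $E=0$ on $\Sigma$, and
\begin{equation}\label{expansion}
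\gamma_z=(1-Kz^2)\gamma+O(z^3),\qquad Z=z-\tfrac16Kz^3+O(z^4).
\end{equation}
In particular, $R\ge6\min_\Sigma K$ on $\bM$.
\end{Lemma}

\begin{proof}
Both parts of \eqref{RZ} follow directly from \eqref{optical}. Differentiating the first gives $Z\na R=6E(\na Z)$. We take the divergence and use $\dv E=\frac16\na R$ and $\na^2Z=-\frac12Z\Ric$ to get $\Delta R=-3|E|^2$. The product metric $dt^2+\bg$ is conformally Einstein, hence Bach flat. Its Bach equation gives
\[
\Delta\Ric=\tfrac13\na^2R+\tfrac16(\Delta R)\bg+\Rm*\Rm,
\]
whose trace-free part is the second equation in \eqref{system}.

On $\Sigma$ we have $|\na Z|=1$ and $\na^2Z=0$. So $\Sigma$ is totally geodesic, $Z=z+O(z^3)$, and $\gamma_z=\gamma-z^2\mathcal N+O(z^3)$, where $\mathcal N=\Rm(\cdot,\partial_z,\partial_z,\cdot)|_\Sigma$. The tangential part of $\na^2Z$ is then $-z\mathcal N+O(z^2)$, and \eqref{optical} gives $\Ric=2\mathcal N$ on $T\Sigma$. The Gauss equation gives $\Ric=K\gamma+\mathcal N$ on $T\Sigma$. Hence $\mathcal N=K\gamma$. With the Codazzi equation, we conclude that $\Ric=2K\bg$ along $\Sigma$. Now $\partial_z^2Z=-Kz+O(z^2)$, which completes \eqref{expansion}. The last assertion holds because $R$ is superharmonic.
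\end{proof}

The next lemma says that there are no shortcuts through the interior. It is a static version of the time delay theorem of Gao-Wald \cite{GW00}. The comparison argument in the optical metric follows the approach of Galloway-Woolgar \cite{GW15}.

\begin{Lemma}\label{short}
On any static filling, $d_{\bg}(a,b)=d_\gamma(a,b)$ for all $a,b\in\Sigma$.
\end{Lemma}

\begin{proof}
The double of $(\bM,\bg)$ has a $C^{2,1}$ metric, and a shortest path in $\bM$ is also shortest in the double. It is therefore a geodesic, and it either lies in $\Sigma$ or meets $\Sigma$ at most at its endpoints.

Let $\rho_a=d_{\bg}(a,\cdot)$. We claim that
\begin{equation}\label{super}
\Delta\rho_a-2\la\na\ln Z,\na\rho_a\ra\le0\quad\text{on}\quad M
\end{equation}
in the barrier sense. Let $\sigma:[0,l]\to\bM$ be a unit speed shortest path from $a$ to a point of $M$. For small $\eta>0$, the function $\rho=\eta+d(\sigma(\eta),\cdot)$ is a smooth upper barrier for $\rho_a$ at $\sigma(l)$. Along $\sigma$, the Riccati inequality and \eqref{optical} give $(\Delta\rho)'\le-\frac12(\Delta\rho)^2+2Z''/Z$. Hence $\theta:=Z^2(\Delta\rho-2Z'/Z)$ satisfies $\theta'\le-\frac12Z^{-2}\theta^2$, and so
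\[
\theta(l)\le2\Big(\int_\eta^lZ^{-2}\Big)^{-1}.
\]
The right side tends to $0$ with $\eta$, because $Z(\sigma(s))\le Cs$. This proves \eqref{super}.

If some shortest path from $a$ to $b$ lies in $\Sigma$, we are done. Otherwise $\rho_a+\rho_b$ attains its minimum $d_{\bg}(a,b)$ in $M$. By \eqref{super} and the strong maximum principle, it is constant on $\bM$. Then any point of $\Sigma\setminus\{a,b\}$ lies on a shortest path from $a$ to $b$, and that path is contained in $\Sigma$ after all.
\end{proof}

A curvature bound gives all higher estimates, by the usual bootstrap for the Bach equation (compare \cite{And08,CG18}).

\begin{Lemma}\label{reg}
Suppose that a static filling satisfies $|{\Rm}|\le1$, that $\gamma$ has injectivity radius at least $1$, and that $|\na_\gamma^jK|\le A_j$ for all $j$. Then Fermi coordinates are defined on $\Sigma\times[0,\pi/2)$, and there
\begin{equation}\label{collar}
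\sin z\le Z\le\sinh z,\qquad (\cos z)^2\gamma\le\gamma_z\le(\cosh z)^2\gamma .
\end{equation}
Moreover $|\na^k\Rm|\le C_k$ on $\bM$, where $C_k$ depends only on $k$ and the numbers $A_j$.
\end{Lemma}

\begin{proof}
Along a normal geodesic we have $|Z''|\le Z$, $Z(0)=0$ and $Z'(0)=1$. Sturm comparison gives the bounds for $Z$, and it shows that the geodesic cannot return to $\Sigma$ before time $\pi$. Rauch comparison gives the bounds for $\gamma_z$, and it excludes focal points before time $\pi/2$. At a nearest cut point of $\Sigma$ which is not focal, two normal geodesics join to form a geodesic returning to $\Sigma$. Hence the cut distance is at least $\pi/2$.

By \eqref{collar}, the collar $\{z\le1\}$ is uniformly noncollapsed. Near $\Sigma$ we use the boundary harmonic coordinates of \cite[Sections 2 and 3]{AKKLT04}. Their construction is local, they exist on half-balls of a uniform size, they restrict to harmonic coordinates of $\gamma$, and $\bg$ is bounded in $C^{1,\alpha}$ in them. In these coordinates the formula for $\Ric$ is an elliptic system for $\bg$. The tangential components have Dirichlet data $\gamma$, and the other components satisfy Neumann conditions determined by the vanishing mean curvature. Thus, for $3<s<\infty$ and $k\ge0$, a $W^{k,s}$ bound for $\Ric$ gives a $W^{k+2,s}$ bound for $\bg$ on a smaller half-ball.

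Given these two bounds, the first equation of \eqref{system}, with $R|_\Sigma=6K$, bounds $R$ in $W^{k+2,s}$. The second equation, with $E|_\Sigma=0$, then bounds $E$ in $W^{k+2,s}$. We start with $k=0$ and iterate. Away from $\Sigma$, the same iteration applies after pulling back by the exponential map to a ball of uniform radius and choosing harmonic coordinates there.
\end{proof}

The metrics in Lemma \ref{reg} are uniformly noncollapsed within any bounded distance of $\Sigma$, by \eqref{collar} and volume comparison in the double. So a sequence of them, pointed within a bounded distance of $\Sigma$, subconverges smoothly up to the boundary in the Cheeger-Gromov sense. The blow-up limits that we shall meet are complete connected $3$-manifolds $(N,\bg)$ with boundary which have the following properties.
\begin{enumerate}[(a)]
\item The system \eqref{system} holds, $R\ge0$, $|{\Rm}|\le1$, and each $\na^k\Rm$ is bounded.
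\item One boundary component is a totally geodesic Euclidean plane $\RR^2$ along which $\Rm=0$, and Fermi coordinates $(y,z)$ are defined on $\RR^2\times[0,1]$.
\item Straight segments in this plane are shortest paths in $N$.
\end{enumerate}
We first show that the scalar curvature controls the full curvature near the boundary.

\begin{Lemma}\label{pinch}
Assume \textup{(a)} and \textup{(b)}, and let $m(y):=\max_{0\le z\le1/4}|{\Rm}|^2(y,z)$. There is a constant $c>0$ such that
\[
R(y,z)\ge c\,z\,m(y)\quad\text{on}\quad\RR^2\times[0,\tfrac14].
\]
\end{Lemma}

\begin{proof}
By the Jacobi equation, the coefficients of $\bg$ on $\RR^2\times[0,1]$ are uniformly elliptic and bounded in every $C^k$. So the constants below do not depend on $y$. Let $D_r$ be the disk of radius $r$ about $y$, and let $Q_r=D_r\times[0,r/4]$. Take a smooth domain $\Omega$ of fixed shape with $D_3\times(0,1)\subset\Omega\subset D_4\times(0,1)$. Let $\delta$ be the Euclidean distance to $\partial\Omega$, so that $\delta=z$ on $Q_2$.

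The Dirichlet Green function of $\Omega$ satisfies $\mathcal G(w,w')\ge c\,\delta(w)\delta(w')$ \cite{HS82,Zha86}. Consequently the Poisson kernel satisfies $\mathcal P(w,\cdot)\ge c\,\delta(w)$. By \eqref{system},
\[
R(w)=3\int_\Omega\mathcal G(w,\cdot)|E|^2+\int_{\partial\Omega}\mathcal P(w,\cdot)R\ \ge\ c\,\delta(w)I,\qquad I:=\int_\Omega\delta|E|^2+\int_{\partial\Omega}R .
\]
Green's formula, applied to $R$ and to the solution of $\Delta\phi=-1$ with $\phi|_{\partial\Omega}=0$, gives $\int_\Omega R\le CI$. Since $R$ is bounded and nonnegative, $|{\Rm}|^2\le C(R+|E|^2)$. Therefore
\begin{equation}\label{weighted}
\int_{Q_2}z|{\Rm}|^2\le CI .
\end{equation}

It remains to show that $\Phi(r):=\sup_{Q_r}|{\Rm}|^2$ satisfies $\Phi(1)\le CI$. By \eqref{system},
\[
|\Delta R|\le C|{\Rm}|,\qquad |\Delta E|\le C\big(|\na^2R|+|{\Rm}|\big),
\]
and both $R$ and $E$ vanish on $\{z=0\}$. We apply the boundary $W^{2,2}$ estimate first to $R$ and then to $E$, and we use the embedding $W^{2,2}\subset C^0$. This gives a fixed exponent $n$ such that, for $1\le r<r'\le2$ and any $\sigma>0$,
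\[
\Phi(r)\le\frac{C}{(r'-r)^{n}}\int_{Q_{r'}}|{\Rm}|^2\le\frac{C}{(r'-r)^{n}}\Big(\sigma\,\Phi(r')+\frac{I}{\sigma}\Big).
\]
In the last step we split the integral at $z=\sigma$ and used \eqref{weighted}. Choosing $\sigma$ to be a small multiple of $(r'-r)^n$, we get $\Phi(r)\le\frac12\Phi(r')+C(r'-r)^{-2n}I$. Since $\Phi$ is bounded, the standard iteration lemma gives $\Phi(1)\le CI$.
\end{proof}

We now push the boundary lines into the interior. This variation is used in the holographic proof of the averaged null energy condition by Kelly-Wall \cite{KW14}. We combine it with the Gauss equation and the logarithmic cutoff, as Schoen-Yau \cite{SY79} do for minimal surfaces.

\begin{Proposition}\label{liouville}
If $(N,\bg)$ satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}, then it is flat.
\end{Proposition}

\begin{proof}
We work in $\{z\le1/4\}$. Let $\II$ and $K_z$ be the second fundamental form and the Gauss curvature of the level sets of $z$, and let $J=\sqrt{\det\gamma_z}$. The Jacobi equation gives
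\[
|\II|\le Cz\sqrt m,\qquad |\gamma_z-\gamma_0|\le Cz^2\sqrt m .
\]
If $\lambda_1,\lambda_2$ are the eigenvalues of $\gamma_z$ relative to $\gamma_0$, then
\begin{equation}\label{trace}
\tr_{\gamma_0}\gamma_z=2J+\big(\sqrt{\lambda_1}-\sqrt{\lambda_2}\big)^2\le2J+Cz^4m .
\end{equation}
By the Riccati equation, the Gauss equation and Lemma \ref{pinch},
\begin{equation}\label{J}
\partial_z^2J=\big(K_z-\tfrac12R+\det\II\big)J\le K_zJ-czm+Cz^2m .
\end{equation}
Transport $\partial_{y^1},\partial_{y^2}$ parallelly along the normal geodesics. We obtain an orthonormal frame $e_1,e_2$ on each level set. With a suitable sign, its connection form $\omega_z$ satisfies $d\omega_z=K_zJ\,dy^1\wedge dy^2$. We also have $\omega_0=0$ and $\partial_z\omega_z=\pm\Rm(\partial_z,\cdot,e_1,e_2)$. Hence $|\omega_z|\le Cz\sqrt m$.

Let $0<\varepsilon\le1/4$, and let $\zeta:\RR^2\to[0,\varepsilon]$ be smooth with compact support. Since $J=1$ and $\partial_zJ=0$ at $z=0$, Taylor's formula, \eqref{J} and Stokes' theorem give
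\begin{equation}\label{area}
\begin{split}
\int_{\RR^2}\big(J(y,\zeta(y))-1\big)dy&=\int_0^\varepsilon\!\!\int_{\RR^2}(\zeta-z)_+\,\partial_z^2J\,dy\,dz\\
&\le\int_{\RR^2}\Big(C|d\zeta|\,\zeta^2\sqrt m-c\,\zeta^3m+C\zeta^4m\Big)dy .
\end{split}
\end{equation}
Consider the curves on the graph of $\zeta$ lying over the coordinate lines. By (c), for $a=1,2$,
\[
\int_\RR\Big(\sqrt{(\gamma_\zeta)_{aa}+(\partial_a\zeta)^2}-1\Big)dy^a\ge0 .
\]
We use $\sqrt s-1\le\frac12(s-1)$, integrate in the other variable, and sum over $a$. The result is
\[
\int_{\RR^2}\big(\tr_{\gamma_0}\gamma_\zeta-2+|d\zeta|^2\big)dy\ge0 .
\]
Together with \eqref{trace}, \eqref{area} and Young's inequality, this yields
\[
(c-C\varepsilon)\int_{\RR^2}\zeta^3m\,dy\le C\int_{\RR^2}|d\zeta|^2dy,
\]
with constants independent of $\varepsilon$ and $\zeta$. Fix $\varepsilon$ with $C\varepsilon<c$. Logarithmic cutoff functions provide $\zeta$ which equals $\varepsilon$ on any given disk and has arbitrarily small Dirichlet energy. Hence $m\equiv0$.

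The nonnegative superharmonic function $R$ thus vanishes at interior points, so it vanishes identically. Then $E\equiv0$ by \eqref{system}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{curv}}]
By Lemma \ref{reg} and scaling, it suffices to treat $k=0$. Suppose that there are fillings of $\gamma_i\in\mathcal K$ with $\Lambda_i:=\max|{\Rm}|\to\infty$, the maximum being attained at $w_i$. We multiply $\bg_i$ by $\Lambda_i$ and $Z_i$ by $\Lambda_i^{1/2}$. Lemma \ref{reg} then applies with uniform constants, $|{\Rm}|(w_i)=1$, and $R\ge-C/\Lambda_i$ by Lemma \ref{ids}. Let $l_i=d(w_i,\Sigma)$. After passing to a subsequence, one of the following cases occurs.

\medskip
\noindent\textbf{Case 1:} $l_i\to\infty$. By Laplacian comparison, there is a radial cutoff function $\eta$, supported in $B(w_i,l_i/2)$ and equal to $1$ on $B(w_i,l_i/4)$, with $-\Delta\eta+2|\na\eta|^2/\eta\le C/l_i$ in the barrier sense. At a maximum point of $\eta Z^{-2}$, the second equation of \eqref{RZ} gives $6\eta Z^{-2}\le C/l_i$. By the first equation of \eqref{RZ},
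\[
-C/\Lambda_i\le R\le6Z^{-2}\le C/l_i\quad\text{on}\quad B(w_i,1).
\]
Since $\na^3R$ is bounded, interpolation along geodesics gives $\na^2R(w_i)\to0$. Then $E(w_i)\to0$ by \eqref{system}. This contradicts $|{\Rm}|(w_i)=1$.

\medskip
\noindent\textbf{Case 2:} $l_i$ is bounded. A subsequence pointed at $w_i$ converges smoothly to a nonflat manifold $N$ with boundary. The surfaces $(\Sigma,\Lambda_i\gamma_i)$, pointed at nearest points to $w_i$, converge to the Euclidean plane. Properties (a) and (b) follow from Lemmas \ref{ids} and \ref{reg}, and (c) follows from Lemma \ref{short}. This contradicts Proposition \ref{liouville}.
\end{proof}

\section{Existence and uniqueness in the spherical case}

From now on $\Sigma=\SS^2$. We say that static fillings $\mathcal F_i=(\bM_i,\bg_i,Z_i)$ \emph{converge} to $\mathcal F=(\bM,\bg,Z)$ if there are diffeomorphisms $\bM\to\bM_i$, equal to the identity in Fermi coordinates on a fixed collar of $\Sigma$, under which $(\bg_i,Z_i)\to(\bg,Z)$ in $C^\infty(\bM)$.

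\begin{Proposition}\label{compact}
Let $\gamma_i\to\gamma$ smoothly on $\SS^2$, and let $\mathcal F_i$ be a static filling of $\gamma_i$. Then a subsequence of $\mathcal F_i$ converges to a static filling of $\gamma$.
\end{Proposition}

\begin{proof}
By Theorem \ref{curv}, after one fixed rescaling Lemma \ref{reg} applies to all $\mathcal F_i$. We drop the index $i$; all constants will be independent of it. Let $\Omega_a=\{z\ge a\}$. By Theorem \ref{neg}, $M$ is a Cartan-Hadamard manifold for the metric $\tg=Z^{-4}\bg$. By \eqref{collar}, the surfaces $\partial\Omega_1$ and $\partial\Omega_{1/4}$ have bounded $\tg$-diameter and $\tg$-area, and the $\tg$-distance between them is at least $\int_{1/4}^1(\sinh z)^{-2}dz>1$.

Any two points of $\Omega_1$ lie on a complete minimizing $\tg$-geodesic, which leaves $\Omega_1$ in both directions. Hence
\begin{equation}\label{diam}
\operatorname{diam}_{\tg}\Omega_1\le\operatorname{diam}_{\tg}\partial\Omega_1\le C .
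\end{equation}

We claim that $V\ge c>0$. By \eqref{collar}, it suffices to consider a point $o\in\Omega_1$. Let $\mathcal S_r$ be the $\tg$-geodesic sphere of radius $r$ about $o$, and let $\mathcal A(r)$ be its $\tg$-area. The unit ball about $o$ lies in $\Omega_{1/4}$. The nearest point projection onto this ball is $1$-Lipschitz and maps $\partial\Omega_{1/4}$ onto $\mathcal S_1$. Thus $\mathcal A(1)\le C$.

Let $\nu$ be the $g$-unit normal of $\mathcal S_r$, and recall $p$ and $S$ from Section 2. The second variation of area, the Gauss equation, the Gauss-Bonnet theorem, \eqref{tilde} and \eqref{sec} give
\begin{align*}
\mathcal A''&=\int_{\mathcal S_r}\big(2\det\II-\Ric_{\tg}(\partial_r,\partial_r)\big)
=8\pi-\int_{\mathcal S_r}\big(2\sec_{\tg}(\nu^\perp)+\Ric_{\tg}(\partial_r,\partial_r)\big)\\
&=8\pi+\int_{\mathcal S_r}V^{-2}\big(6+2S+2\la p,\nu\ra_g^2\big).
\end{align*}
Since $S>0$, we have $|dV|_{\tg}=|p|_g<\sqrt3$. Put $\varepsilon=V(o)/\sqrt3$ and $\sigma=r+\varepsilon$. Then $V\le\sqrt3\,\sigma$ on $\mathcal S_r$, so $\mathcal A''\ge8\pi+2\mathcal A/\sigma^2$. Equivalently,
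\[
\big(\sigma^4(\mathcal A/\sigma^2)'\big)'\ge8\pi\sigma^2 .
\]
Integrating twice from $\mathcal A(0)=\mathcal A'(0)=0$, we obtain
\[
C\ge\frac{\mathcal A(1)}{(1+\varepsilon)^2}\ge\frac{8\pi}{3}\int_\varepsilon^{1+\varepsilon}\frac{\sigma^3-\varepsilon^3}{\sigma^4}\,d\sigma\ge\frac{8\pi}3\Big(\ln\frac{1+\varepsilon}{\varepsilon}-\frac13\Big).
\]
This bounds $\varepsilon$ from below and proves the claim.

Thus $Z\le C$, and $\bg=Z^4\tg$ has bounded diameter by \eqref{diam}. Since $V$ is $g$-subharmonic, \eqref{collar} also gives $Z\ge\sin1$ on $\Omega_1$. All derivatives of $Z$ are bounded, by $|dZ|_{\bg}<\sqrt3$ and \eqref{optical}. A subsequence therefore converges in the Cheeger-Gromov sense to a compact solution of \eqref{optical}, on which $Z$ is a defining function of the boundary.

The restrictions of the convergence diffeomorphisms to the boundary subconverge smoothly to an isometry onto $(\SS^2,\gamma)$. We use it to identify the limit boundary with $\SS^2$. The normal exponential maps then converge smoothly too. After a correction by diffeomorphisms tending to the identity, the convergence diffeomorphisms preserve Fermi coordinates on a fixed collar.
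\end{proof}

For the deformation argument we need the boundary regularity theorem of Chru\'sciel-Delay-Lee-Skinner.

\begin{Theorem}\cite[Theorem A]{CDLS05}\label{CDLS}
Let $G$ be a metric with $\Ric_G=-3G$ on the interior of a compact $4$-manifold $\overline X$. Suppose that $G$ has a $C^2$ conformal compactification with smooth boundary metric $\hat G$. Then there is a $C^1$ collar diffeomorphism, equal to the identity on $\partial\overline X$, which brings $G$ to the form $\rho^{-2}(d\rho^2+\hat G_\rho)$, where $\hat G_\rho$ is smooth up to $\rho=0$ and $\hat G_0=\hat G$.
\end{Theorem}

The next proposition is the deformation theorem of \cite{GL91,Biq00,Lee06}, carried out among invariant tensors. Theorem \ref{nondeg} makes it unconditional.

\begin{Proposition}\label{open}
Let $\gamma_\tau$ be a smooth path of metrics on $\Sigma$, and let $\mathcal F=(\bM,\bg,Z)$ be a static filling of $\gamma_{\tau_0}$. For $\tau$ near $\tau_0$ there are static fillings $\mathcal F(\tau)$ of $\gamma_\tau$ with the following properties.
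\begin{enumerate}[(1)]
\item The underlying topological manifold of $\mathcal F(\tau)$ is $\bM$. As $\tau\to\tau_0$, its optical metric and its function $1/V$ converge uniformly to $\bg$ and $Z$.
\item If $\tau_i\to\tau_0$, and if $\mathcal F_i$ are fillings of $\gamma_{\tau_i}$ converging to $\mathcal F$, then $\mathcal F_i$ is equivalent to $\mathcal F(\tau_i)$ for large $i$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $K_\tau$ be the Gauss curvature of $\gamma_\tau$. Let $\chi(z)$ be a cutoff function supported in the Fermi collar and equal to $1$ near $\Sigma$. Define
\begin{align*}
\bg_\tau&=\bg+\chi\big[(1-K_\tau z^2)\gamma_\tau-(1-K_{\tau_0}z^2)\gamma_{\tau_0}\big],\\
Z_\tau&=Z-\tfrac16\chi\,(K_\tau-K_{\tau_0})z^3,\qquad G_\tau=Z_\tau^{-2}(dt^2+\bg_\tau).
\end{align*}
The pair $(\bg_\tau,Z_\tau)$ has the expansion \eqref{expansion} with boundary metric $\gamma_\tau$. With respect to $\bg_\tau$, this gives
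\[
\Ric=2K_\tau\bg_\tau+O(z),\qquad \na^2Z_\tau=-K_\tau z\,\bg_\tau+O(z^2),\qquad 1-|\na Z_\tau|^2=K_\tau z^2+O(z^3).
\]
So the right side of \eqref{conf} is smooth on $\SS^1\times\bM$ and vanishes on the boundary. Hence $\Ric_{G_\tau}+3G_\tau$ lies in $C^{k,\alpha}_3$ for every $k$ and depends smoothly on $\tau$ in that space.

Let $\beta_G=-\dv_G+\frac12d\tr_G$ be the Bianchi operator, and let $\delta_G^*$ be the symmetrized covariant derivative. For small $O(2)$-invariant $h\in C^{2,\alpha}_{5/2}$, put $G=G_\tau+h$ and
\[
\mathcal E(\tau,h):=\Ric_G+3G+\delta_G^*\beta_{G_\tau}(G)\in C^{0,\alpha}_{5/2}.
\]
Then $\mathcal E(\tau_0,0)=0$, and the derivative of $\mathcal E$ in $h$ at this point is $\frac12P$. By Theorem \ref{nondeg}, $P$ is injective on invariant tensors.

It is also surjective on them. Indeed, $P$ is symmetric and has index zero, so its range is the $L^2$-orthogonal complement of its kernel. The $O(2)$-average of any kernel element vanishes by Theorem \ref{nondeg}. Thus every invariant tensor lies in the range, and averaging gives an invariant preimage. By the implicit function theorem, $\mathcal E(\tau,\cdot)$ has a unique small invariant zero $h_\tau$, and $h_\tau\to0$ as $\tau\to\tau_0$. It is smooth in the interior by elliptic regularity.

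Let $G=G_\tau+h_\tau$ and $\omega=\beta_{G_\tau}(G)$. Applying $\beta_G$ to $\mathcal E=0$ gives $(D^*D-\Ric_G)\omega=0$. Since $\Ric_G<0$ and $|\omega|\to0$ at infinity, the maximum principle gives $\omega=0$. So $G$ is Einstein. Being $O(2)$-invariant, it has the form \eqref{defG}. Since $h_\tau\in C^{2,\alpha}_{5/2}$, the metric $Z_\tau^2G$ is $C^2$ up to the boundary, where it induces $dt^2+\gamma_\tau$.

We apply Theorem \ref{CDLS}. The function $\rho$ satisfies $|d\ln\rho|_G=1$ near infinity and $\rho/Z_\tau\to1$. These conditions determine it near infinity. Indeed, if $\rho'$ also satisfies them, then $\ln(\rho'/\rho)$ is nondecreasing and tends to $0$ along the gradient lines of $-\ln\rho$. So $\rho'\le\rho$, and equality follows by symmetry. Therefore $\rho$ is invariant, and in the new collar $O(2)$ acts through its action on the boundary. It follows that $\hat G_\rho=u^2dt^2+\hat\gamma_\rho$, with $u$ and $\hat\gamma_\rho$ smooth and independent of $t$, and with $u=1$ at $\rho=0$. Hence
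\[
1/V=\rho/u,\qquad V^{-2}g=u^{-2}(d\rho^2+\hat\gamma_\rho)
\]
are smooth in this collar. This defines $\mathcal F(\tau)$, and (1) follows from $h_\tau\to0$.

To prove (2), pull $\mathcal F_i$ back to $\bM$. The differences $\bg_i-\bg_{\tau_i}$ and $Z_i-Z_{\tau_i}$ tend to $0$ in $C^\infty(\bM)$. By \eqref{expansion} they are $O(z^3)$ and $O(z^4)$, respectively. So the Einstein metrics $G_i$ of $\mathcal F_i$ satisfy $G_i-G_{\tau_i}\to0$ in $C^{k,\alpha}_{5/2}$ for every $k$.

For a small invariant vector field $\xi\in C^{3,\alpha}_{5/2}$, let $\phi_\xi=\exp^{G_{\tau_0}}\xi$, and consider the equation
\[
\beta_{G_{\tau_i}}(\phi_\xi^*G_i)=0 .
\]
At the limiting data, its linearization in $\xi$ is the isomorphism $D^*D+3$ of Theorem \ref{Lee}. By the implicit function theorem, it has invariant solutions $\xi_i\to0$ for large $i$. Then $\phi_{\xi_i}^*G_i-G_{\tau_i}$ is a small invariant zero of $\mathcal E(\tau_i,\cdot)$, so it equals $h_{\tau_i}$. An $O(2)$-invariant vector field is tangent to the totally geodesic slices $\{t\}\times M$. Hence $\phi_{\xi_i}$ is induced by a diffeomorphism of $M$, which extends continuously by the identity on $\Sigma$. This map preserves $V$ and the optical metrics. It therefore preserves Fermi coordinates and is smooth up to the boundary. So it is the required equivalence.
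\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $\gamma_\tau=(1-\tau)g_{\SS^2}+\tau\gamma$ for $\tau\in[0,1]$, where $g_{\SS^2}$ is the unit round metric. Let $n(\tau)$ be the number of equivalence classes of static fillings of $\gamma_\tau$. Propositions \ref{compact} and \ref{open}(2) show that $n(\tau)$ is finite. We claim that $n$ is locally constant.

Fix $\tau_0$, and let $\mathcal F^1,\dots,\mathcal F^{n(\tau_0)}$ represent the fillings of $\gamma_{\tau_0}$; the list may be empty. If $\tau_i\to\tau_0$, then any sequence of fillings of $\gamma_{\tau_i}$ subconverges to some $\mathcal F^j$, by Proposition \ref{compact}. By Proposition \ref{open}(2), for $\tau$ near $\tau_0$ every filling of $\gamma_\tau$ is therefore equivalent to some $\mathcal F^j(\tau)$. Thus $n(\tau)\le n(\tau_0)$.

Suppose next that $\mathcal F^j(\tau_i)$ and $\mathcal F^l(\tau_i)$ are equivalent for a sequence $\tau_i\to\tau_0$. By Proposition \ref{open}(1), the equivalences are homeomorphisms from $\mathcal F^j$ to $\mathcal F^l$ whose bi-Lipschitz constants tend to $1$. They subconverge to a distance preserving bijection which preserves $Z$ and fixes $\Sigma$. This map is smooth in the interior by the Myers-Steenrod theorem, and it is the identity in Fermi coordinates. Hence $j=l$. So $n(\tau)\ge n(\tau_0)$ for $\tau$ near $\tau_0$, and the claim follows.

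By Theorem \ref{neg}, every filling of $\SS^2$ is a ball, and in particular it is orientable. Theorem \ref{round} then gives $n(0)=1$. Hence $n(1)=1$. Continuous dependence on $\gamma$ follows from this uniqueness and Proposition \ref{compact}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Let $\varphi$ be an isometry of $\gamma$. Composing the identification $\partial\bM=\SS^2$ with $\varphi$ produces another static filling of $\gamma$. By Theorem \ref{main} it is equivalent to the original one, and the equivalence gives the extension required in (1). For (2), take the metric $V^2dt^2+g$ on $(\RR/L\mathbb Z)\times M$. It is Einstein, and $dt^2+\bg$ is a smooth compactification of it.
\end{proof}

\end{document}
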